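\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\qedsymbol}{Q.E.D.}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Maximal averages over hypersurfaces in $\R^4$]
{Maximal averages over hypersurfaces in $\R^4$: the sharp range for $p>2$,
and its failure in $\R^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the maximal operator $\M$ associated to an arbitrary smooth
hypersurface of finite type in $\R^4$, localized near a point. We prove that
$\M$ is bounded on $L^p$ for $p>\max\{h,2\}$, where $1/h$ is the
integrability index of the distance to the tangent hyperplane at that point.
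If this hyperplane misses the origin, the threshold $h$ cannot be lowered.
This extends the theorem of Ikromov, Kempe and M\"uller from $\R^3$ to $\R^4$.

As consequences we obtain, in $\R^4$, the conjecture of Stein and
Iosevich--Sawyer on Fourier decay, and the integrability conjecture of
Iosevich and Sawyer for analytic hypersurfaces.

Dimension four is the last in which the theorem holds: both the theorem and the
integrability conjecture fail for a smooth hypersurface in $\R^5$, and for a
polynomial graph in $\R^{23}$. That conjecture also fails at the critical
exponent for a smooth surface in $\R^3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given a smooth hypersurface $S\subset\R^n$ with surface measure $d\sigma$ and
a density $0\le\rho\in C_0^\infty(S)$, put
\[
A_tf(x):=\int_Sf(x-ty)\rho(y)\,d\sigma(y),\qquad
\M f(x):=\sup_{t>0}|A_tf(x)|.
\]
For spheres, the $L^p$-theory of $\M$ is due to Stein \cite{St} and Bourgain
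\cite{B}. Greenleaf \cite{Gl} and Sogge \cite{So} treated hypersurfaces with
non-vanishing principal curvatures; one such curvature suffices for all $p>2$.
In the range $p>2$ the problem therefore concerns the points where all
curvatures vanish.

To measure the degeneracy of such a point, let $d_H$ be the distance to an
affine hyperplane $H$, and set
\[
h(x^0,S):=\inf\big\{p>0:\ d_{x^0+T_{x^0}S}^{-1/p}
\text{ is integrable on $S$ near }x^0\big\}.
\]
This is the reciprocal of the contact index of \cite{IKM}. It is finite exactly
when $S$ is of \emph{finite type} at $x^0$, i.e., has finite order of contact
with its tangent hyperplane. For $n=3$ it coincides with Varchenko's height
\cite[Theorem 1.13]{IKM}. We call $x^0$ \emph{transversal} if
$0\notin x^0+T_{x^0}S$.

Iosevich and Sawyer \cite{IS1} showed that $L^p$-boundedness of $\M$ implies
\begin{equation}\label{IS}
\int_Sd_H^{-1/p}\rho\,d\sigma<\infty
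\quad\text{for every hyperplane $H$ with }0\notin H.
\end{equation}
In particular $p\ge h(x^0,S)$ at each transversal point with $\rho(x^0)>0$.
Two conjectures are formulated in \cite{IS2}. The first says that \eqref{IS} is
sufficient when $p>2$. The second, due to Stein for $\beta=1/2$, says that
decay of order $\beta\le1/2$ of $\widehat{\rho d\sigma}$ implies boundedness
for $p>1/\beta$.

Plane curves were treated by Iosevich \cite{I}. For $n=3$, the main theorem of
Ikromov, Kempe and M\"uller \cite[Theorem 1.2]{IKM} gives boundedness for
$p>\max\{h(x^0,S),2\}$ near every transversal point of finite type; see also
Greenblatt \cite{G1}. For $n\ge4$, sharp results have been obtained for classes
of convex hypersurfaces \cite{IS2,IU}, under non-degeneracy conditions on the
Newton polyhedron \cite{G2}, and recently, by Ikromov and Toshpulatov
\cite{IT}, for polynomial graphs in $\R^4$ whose Gaussian curvature vanishes
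identically. Two further recent results hold in every dimension. Oh \cite{O}
proved the second conjecture for $\beta=1/2$. Lee, Lee, Oh and Oh
\cite[Theorem 1.3]{LLOO} proved boundedness for all $p>2$ near any
non-transversal point of an analytic hypersurface. To our knowledge, the case
of a general point with $h>2$ has remained open for every $n\ge4$, even for
analytic $S$.

Our main result settles it for $n=4$.

\begin{thm}\label{main}
Let $S$ be a smooth hypersurface in $\R^4$ which is of finite type at $x^0$,
and put $h_0:=\max\{h(x^0,S),2\}$. Then $x^0$ has a neighborhood $U\subset S$
with the following properties.
\begin{enumerate}
\item[(a)] If $\rho\in C_0^\infty(U)$, then $\M$ is bounded on $L^p(\R^4)$ for
every $p>h_0$.
\item[(b)] $h(x,S)\le h_0$ for every $x\in U$.
\item[(c)] If $\rho\in C_0^\infty(U)$, then
$\widehat{\rho d\sigma}(\xi)=O(|\xi|^{-\beta})$ as $|\xi|\to\infty$, for every
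$\beta<1/h_0$.
\end{enumerate}
\end{thm}

Transversality is not assumed; it is needed only for sharpness. Theorem 1.2 of
\cite{IKM} is the special case of a cylinder $S'\times\R$ over a surface
$S'\subset\R^3$, and it is not used in our proof. For the two conjectures we
obtain the following.

\begin{cor}\label{cor}
Let $S\subset\R^4$ be a smooth compact hypersurface, and let $\rho>0$ on $S$.
\begin{enumerate}
\item[(a)] If $\widehat{\rho d\sigma}(\xi)=O(|\xi|^{-\beta})$ with
$0<\beta\le1/2$, then $\M$ is bounded on $L^p$ for $p>1/\beta$.
\item[(b)] If $S$ is analytic and $p>2$, then $\M$ is bounded on $L^p$ if and
only if \eqref{IS} holds.
\item[(c)] If all points of $S$ are transversal, the same equivalence holds
without analyticity for every $p>2$ other than $\sup_xh(x,S)$.
\end{enumerate}
\end{cor}

The next theorem shows that Theorem \ref{main} has no analogue in higher
dimensions.

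\begin{thm}\label{counter}
In each of the following cases there are a smooth hypersurface $S\subset\R^n$,
all of whose points are transversal and of finite type, and a point $x^0\in S$,
such that \eqref{IS} holds for every $\rho$, whereas $\M$ is unbounded on $L^p$
whenever $\rho(x^0)>0$:
\begin{enumerate}
\item[(a)] $n=5$, $h(x,S)\le2$ everywhere, and $p$ is any exponent in $(2,3]$;
\item[(b)] $n=3$ and $p=h(x^0,S)=3$;
\item[(c)] $n=23$, $S$ is a piece of the graph of a polynomial, and $p$ is some
exponent with $p>h(x^0,S)>2$.
\end{enumerate}
\end{thm}

Cylinders over these examples work in all larger dimensions. Part (b) answers
negatively the endpoint question left open after Corollary 1.9 of \cite{IKM}.

The examples do not contradict the conjecture on Fourier decay, which we leave
open for $n\ge5$. Nor do we treat $p\le2$; for that range in $\R^3$ see
\cite{BDIM,BIM,BLMW}.

\subsection{Plan of the proof of Theorem \ref{main} and of the paper}

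At frequency $\lambda=1/\delta$, local smoothing gains a power of $\lambda$ on
$L^q$ for large $q$. As in Oh's work \cite{O}, it is then enough to prove an
estimate at $p=1/\beta$ with a loss of $\lambda^\ve$, and such a loss allows us
to replace $S$ by a piecewise polynomial graph. Let $A$ be a semialgebraic
piece, and let $W(A)$ be the largest measure of a part of $A$ lying within
$\delta$ of a hyperplane. The stationary set theorem of Basu, Guo, Zhang and
Zorin-Kranich \cite{BGZZ}, which was applied to this circle of problems in
\cite{LLOO}, bounds the contribution of $A$ on $L^2$ by $\lambda^{1/2}W(A)$. On
$L^\infty$ the bound is $|A|$. So we need a partition into few pieces
satisfying, up to small losses,
\[
W(A)^{2\beta}|A|^{1-2\beta}\lesssim\delta^\beta .
\]

The construction of this partition in Section \ref{sec:dec} is the main new
step. If a large proportion of $A$ is close to a hyperplane, a Remez type
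inequality from Section \ref{sec:semi} shows that all of $A$ is fairly close to
it. The lemmas of Section \ref{sec:enl} then produce a much larger set which is
equally close, and this forces $A$ to be small. The exponents in these lemmas
are just sufficient when $S$ has dimension three.

This argument requires sublevel set estimates which are uniform over all
hyperplanes. In Section \ref{sec:unif} we derive them from the hypothesis on
the single hyperplane $x^0+T_{x^0}S$, by means of the same partition and of
Karpushkin's stability theorem. Section \ref{sec:max} completes the proof of
Theorem \ref{main}. Corollary \ref{cor} and Theorem \ref{counter} are proved in
Section \ref{sec:rest}.

\section{Auxiliary statements on semialgebraic families}\label{sec:semi}

A \emph{semialgebraic family} consists of the fibers $X_z$ of one semialgebraic
set; families of functions are defined through their graphs. Constants may
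depend on the family, but never on the parameter $z$. We use freely the
standard facts from \cite{BCR}: quantifier elimination, semialgebraic choice,
curve selection, Puiseux expansions and \L ojasiewicz's inequality. Recall also
that the sets of a family have boundedly many components, and that the
functions of one variable in a family are $C^2$ and monotone between boundedly
many points.

Volume is not semialgebraic in $z$, so we shall use a substitute. A \emph{box}
with sides $r_1,\dots,r_d$ is a set
\[
\{x:\ x_1\in I_1,\ x_2\in I_2(x_1),\ \dots,\ x_d\in I_d(x_1,\dots,x_{d-1})\},
\]
where each $I_j(\cdot)$ is an interval of length $r_j$. Let $v(X)$ be the
supremum of $r_1\cdots r_d$ over the boxes contained in $X$, or $0$ if there
are none.

\begin{lemma}\label{box}
For a semialgebraic family $X_z\subset[-1,1]^d$, the function $v(X_z)$ is
semialgebraic, and
$|X_z|\log^{1-d}(2+1/|X_z|)\lesssim v(X_z)\le|X_z|$.
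\end{lemma}

\begin{proof}
The definition of $v$ is a first order formula, and the upper bound is Fubini's
theorem. The fibers of $X=X_z$ in the last variable which have measure less
than $2^{-d}|X|$ carry at most half of $|X|$, and each fiber has boundedly many
components. Hence for some dyadic $r_d$ the set $X'\subset\R^{d-1}$ of points
whose fiber contains an interval of length $r_d$ satisfies
$r_d|X'|\gtrsim|X|/\log(2+1/|X|)$. Now use induction on $d$.
\end{proof}

We say that an interval $I$ \emph{avoids} a set $Z$ if $\dist(I,Z)\ge|I|$.
Inequalities like the following one are familiar for algebraic functions
(cf.\ \cite{RY}). What matters here is that the exponent depends only on the
dimension of the space.

\begin{lemma}\label{remez}
Let $\|\cdot\|_{z,t}$, $t\in\R$, be a semialgebraic family of seminorms on
$\R^{r+1}$. There is a semialgebraic family of finite sets $Z_z$ such that, if
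$I$ avoids $Z_z$ and $J\subset I$ is an interval, then
\[
\sup_{t\in I}\|g\|_{z,t}\lesssim(|I|/|J|)^r\sup_{t\in J}\|g\|_{z,t},
\qquad g\in\R^{r+1}.
\]
\end{lemma}

\begin{proof}
We suppress $z$. A seminorm is comparable to the maximum of the moduli of $r+1$
linear forms, and these can be chosen semialgebraically. It therefore suffices
to treat $|g(t)|$, where $g(t)=\sum_{j=0}^rg_ju_j(t)$ with semialgebraic $u_j$.

Let $r=0$. The function $u=u_0$ satisfies a non-trivial equation
$\sum_ja_j(t)u^j=0$ of bounded degree, with polynomials $a_j$ chosen
semialgebraically in $z$. Put into $Z$ the discontinuities of $u$, the boundary
of its zero set, and the real parts of the complex roots of the non-zero $a_j$.
If $I$ avoids $Z$, each non-zero $|a_j|$ varies on $I$ by a bounded factor.
Unless $u=0$ on $I$, it has no zero there, and at each point the two largest
terms of the equation are comparable. Thus $\log|u|$ stays within bounded
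distance of a set of bounded cardinality. Being continuous, it has bounded
oscillation on $I$.

Let $r\ge1$. Put into $Z$ the points where some $u_j$ is not $C^1$, and the
sets given by induction for $u_0$, for $(u_j)_{j\ge1}$ and for
$((u_j/u_0)')_{j\ge1}$, undefined values being replaced by $0$. If $u_0=0$ on
$I$, we are done. Otherwise $|u_0|$ is comparable to a constant on $I$, and it
suffices to estimate $G=g/u_0$. Since $G$ has boundedly many intervals of
monotonicity, $\int_J|G'|\lesssim\sup_J|G|$. Hence
$|G'|\lesssim|J|^{-1}\sup_J|G|$ on half of $J$, and so on a subinterval of
comparable length. By induction,
$\sup_I|G'|\lesssim(|I|/|J|)^{r-1}|J|^{-1}\sup_J|G|$. Integration gives the
claim.
\end{proof}

\begin{lemma}[\cite{BGZZ}]\label{stat}
If $A\subset[0,1]^d$ ranges over a semialgebraic family and $\Phi$ over the
real polynomials of degree at most $D$, then
\[
\Big|\int_Ae^{i\Phi}dx\Big|\lesssim
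\sup_{c\in\R}|\{x\in A:|\Phi(x)-c|\le1\}|.
\]
\end{lemma}

\begin{proof}
Theorem 1.1 of \cite{BGZZ} is this estimate for $A=[0,1]^d$ and any bounded
semialgebraic phase, with a constant depending only on $d$ and the complexity
of the phase. Apply it to the phase equal to $\Phi$ on $A$ and to $Rx_1$
elsewhere, and let $R\to\infty$.
\end{proof}

\section{Choice of coordinates and enlargement of sublevel sets}\label{sec:enl}

Until the end of Section \ref{sec:max}, $S$ is as in Theorem \ref{main}. After
a rotation, it is given near $x^0$ as $x^0+\{(x,\phi(x))\}$, where $\phi$ is
smooth near $0\in\R^3$ and vanishes there to finite order $m\ge2$. The letter
$\Omega$ denotes small balls about $0$, and $\ell$ denotes affine functions. We
put
\[
W_\delta(A):=\sup_\ell|\{x\in A:|\phi(x)-\ell(x)|\le\delta\}|.
\]
Adding constants to $\ell$ shows that $W_{C\delta}(A)\lesssim_CW_\delta(A)$.

A \emph{frame} is a pair $(e,e')$ of the form $((0,1,a),(0,0,1))$ or
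$((0,a,1),(0,1,0))$ with $|a|\le1$. We call a function $g$
\emph{$(\beta,\nu)$-nondegenerate} on a set if, at each of its points and for
each frame,
\[
\max_{2\le k\le3/\beta}|\partial_3^kg|\ge\nu,\qquad
\max_{i+j\ge2,\ i+2j\le4/\beta}|\partial_e^i\partial_{e'}^jg|\ge\nu .
\]
This property persists if $\beta$ is decreased or an affine function is added
to $g$.

\begin{lemma}\label{coord}
Suppose that $|\{x\in\Omega:|\phi|\le\eta\}|\lesssim\eta^\beta$, where
$0<\beta\le1/2$. After a rotation of $\R^3$, we have $\partial_3^m\phi(0)\ne0$,
and $\phi$ is $(\beta,c)$-nondegenerate near $0$ for some $c>0$.
\end{lemma}

\begin{proof}
Testing the hypothesis on small balls gives $m\le3/\beta$. Let $\phi_k$ be the
homogeneous Taylor term of degree $k$, and let $q$ be the least integer greater
than $4/\beta$. Consider the algebraic set $Z$ of unit vectors at which
$\phi_k$ vanishes to order at least $q-k$ for every $k<q$.

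If $Z$ were infinite, it would contain an arc. On the set of points $r\omega$
with $0<r\le s$, $|\omega|=1$ and $\dist(\omega,Z)\le s$, which would have
volume $\gtrsim s^4$, we have $|\phi|\lesssim s^q$. This contradicts
$q\beta>4$. So $Z$ is finite.

A generic real plane $\Pi$ through $0$ misses $Z$. Moreover, for each non-zero
$\phi_k$ with $k<q$, the projective line given by $\Pi$ meets the reduced
complex curve $\{\phi_k=0\}$ transversally, at smooth points. Thus $\phi_k$ and
$\phi_k|_\Pi$ vanish to the same order at every point of $\Pi\setminus\{0\}$.
Rotate so that $\Pi=\{x_1=0\}$ and $\phi_m(0,0,1)\ne0$.

Given a frame, some $\phi_k|_\Pi$ vanishes at $e$ to an order $j<q-k$. Then
$\partial_e^{k-j}\partial_{e'}^j\phi(0)\ne0$, where $k\ge2$ and
$(k-j)+2j\le4/\beta$. Since the set of frames is compact, the lemma follows by
continuity.
\end{proof}

In the rest of this section, $0<b\le1/2$, $0<\nu\le1$, and $g$ is a polynomial
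of degree at most $D$. We assume that on $[-4,4]^3$ it is
$(b,\nu)$-nondegenerate and its derivatives of order at least two are bounded
by $1$. Constants may depend on $b$ and $D$. We write $[g]_{0,X}$, $[g]_{1,X}$
and $[g]_{2,X}$ for the distances, in the supremum norm on $X$, from $g$ to
zero, to the constants and to the affine functions.

Take $x\in[-1,2]^3$, a frame, and $0<s,T\le1$. Let
\[
R=\{x+ue+u'e':|u|\le s,\ |u'|\le T\},
\]
and for $0\le\theta\le1$ define $R^\theta$ in the same way with $s^\theta$ and
$T^\theta$. If $c_{ij}$ are the coefficients of $g$ in the variables $u,u'$,
then by equivalence of norms
\begin{equation}\label{coef}
[g]_{k,R}\sim\max_{i+j\ge k}|c_{ij}|s^iT^j,\qquad k=0,1,2.
\end{equation}
For $i+j\ge2$ we have $|c_{ij}|\lesssim|c_{ij}|^\theta$. Consequently
\begin{equation}\label{convex}
[g]_{0,R^\theta}\lesssim[g]_{0,R}+\min\{s,T\}^{\theta-1}[g]_{1,R}
+[g]_{2,R}^\theta .
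\end{equation}
The same statements hold, with one variable, for segments.

\begin{lemma}\label{segment}
Let $I\subset[0,1]^3$ be a segment parallel to the $x_3$-axis. Then
$|I|^3\lesssim(\nu^{-1}[g]_{2,I})^b$. For $1\le\Lambda\le1/|I|$, the concentric
dilate $\Lambda I$ satisfies
\[
[g]_{0,\Lambda I}\lesssim[g]_{0,I}+\Lambda[g]_{1,I}
+\nu^{-1}\Lambda^{3/b}[g]_{2,I}.
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{coef} and nondegeneracy. If
$|I|^{\theta-1}=\Lambda$, it gives
$[g]_{2,I}^{\theta-1}\lesssim\nu^{-1}\Lambda^{3/b}$. Now apply \eqref{convex}.
\end{proof}

In two variables the exponent $3/b$ improves to $2/b$. A \emph{strip} is a set
\[
\Sigma=\{(x_1,t,w):t\in I,\ |w-\psi(t)|\le T\},
\]
where $x_1\in[0,1]$ is fixed, $I\subset[0,1]$ is an interval, $0<T\le1$, and
$\psi:I\to[0,1]$ belongs to a fixed semialgebraic family. Its area is denoted
by $|\Sigma|$.

\begin{lemma}\label{strip}
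Let $\Sigma$ be a strip and $\Lambda\ge1$. Either
$|\Sigma|\lesssim\Lambda(\nu^{-1}[g]_{2,\Sigma})^b$, or there is a subset of
$\{x_1\}\times[-4,4]^2$ of area $\gtrsim\Lambda|\Sigma|$ on which
\[
|g|\lesssim[g]_{0,\Sigma}+\Lambda[g]_{1,\Sigma}
+\nu^{-1}\Lambda^{2/b}[g]_{2,\Sigma}.
\]
\end{lemma}

\begin{proof}
We may replace $\Sigma$ by a subset of comparable area, and we may interchange
$x_2$ and $x_3$, since only the condition on frames will be used. We first
arrange in this way that $\psi$ is $C^2$ and that, with $l=|I|$ and a constant
$\kappa\ge0$,
\begin{equation}\label{normal}
|\psi'|\le1,\qquad T\lesssim l,\qquad|\psi''|\sim\kappa,\qquad
\kappa l\lesssim1.
\end{equation}
By the case $r=0$ of Lemma \ref{remez}, we can shrink $I$ by a bounded factor
so that $\psi$ is $C^2$, $|\psi'|\sim a:=\sup_I|\psi'|$, and $|\psi'|-1$ does
not change sign. If $al\le T/2$, then $\Sigma$ contains an axis-parallel
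rectangle of comparable area, which we view as a strip about its longer
midline. If $al>T/2$ and $|\psi'|\le1$, the first two conditions already hold.
If $al>T/2$ and $|\psi'|\ge1$, take the strip of half-width $T/(8a)$ about the
graph of $\psi^{-1}$, over the image of the middle half of $I$. One more
shrinking gives the third condition, and the fourth follows from the first.

Put $s=\min\{l,(T/\kappa)^{1/2}\}$ and $\mu=\min\{s^2,T\}$. By \eqref{normal},
$|\Sigma|\lesssim\mu$. For $t$ in the middle half of $I$, let $R_t$ be the
parallelogram with center $(x_1,t,\psi(t))$, frame
$((0,1,\psi'(t)),(0,0,1))$ and parameters $s,T$. A fixed small dilate of $R_t$
lies in $\Sigma$. So \eqref{coef} and nondegeneracy give
\[
[g]_{k,R_t}\lesssim[g]_{k,\Sigma},\qquad
\nu\mu^{2/b}\lesssim[g]_{2,\Sigma};
\]
here we used $s^iT^j\ge\mu^{i/2+j}$. If $\Lambda\mu\ge1$, then
$|\Sigma|\lesssim\Lambda\mu^2$, and the first alternative holds.

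Otherwise choose $\theta\in(0,1]$ with $\mu^{\theta-1}=\Lambda$. By
\eqref{convex}, the asserted bound for $|g|$ holds on $\bigcup_tR_t^\theta$. It
remains to show that this union has area $\gtrsim\Lambda lT$.

If $\mu=T$, the segments through the centers in the direction $e'$ cover an
area $\sim lT^\theta=\Lambda lT$.

If $\mu=s^2$ and $s=l$, one parallelogram is enough: its area is
$\sim(lT)^\theta\gtrsim lT\,l^{2(\theta-1)}=\Lambda lT$.

If $\mu=s^2=T/\kappa$, we use the tangent segments. The map
$(t,u)\mapsto(t+u,\psi(t)+u\psi'(t))$ is injective for $0<u\le s^\theta$,
because $\psi''$ has constant sign. Its Jacobian has size $\kappa u$. Hence its
image has area $\sim\kappa ls^{2\theta}=\Lambda lT$.
\end{proof}

\section{The domain decomposition}\label{sec:dec}

For a cube $Q=x_Q+\tau[0,1]^3$ we write $Q^*=x_Q+\tau[-4,4]^3$.

\begin{prop}\label{key}
Let $0<b\le\beta\le1/2$, let $\phi$ be $(\beta,c)$-nondegenerate on $\Omega$,
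and let $D>4/\beta$ be an integer. Let $\delta>0$ be small, and let $Q$ be a
cube of side $\tau=\delta^{1/D}$ with $Q^*\subset\Omega$. Suppose that, for
some $B\ge1$,
\[
W_\eta(Q^*)\le B\eta^b\quad\text{for all }\eta\ge\delta.
\]
Then $Q$ has a finite partition into sets $A$, taken from a semialgebraic
family depending only on $D$, such that
\begin{equation}\label{keyest}
\sum_AW_\delta(A)^{2b}|A|^{1-2b}\lesssim B\tau^{-9}\delta^b .
\end{equation}
The constant is independent of $\delta$, $Q$ and $B$.
\end{prop}

\begin{proof}
Let $P$ be the Taylor polynomial of $\phi$ of degree $D$ at $x_Q$. On $Q^*$ we
have $|\phi-P|\le\delta$. The polynomial $f(x)=P(x_Q+\tau x)$ satisfies the
assumptions on $g$ in Section \ref{sec:enl} with $\nu\sim\tau^{4/\beta}$, and
\begin{equation}\label{hyp}
|\{x\in[-4,4]^3:|f-\ell|\le\eta\}|\lesssim B'\eta^b
\quad(\eta\ge\delta),\qquad B':=B\tau^{-3}.
\end{equation}
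Put $L=\log(1/\delta)$. We shall partition $[0,1]^3$ into $O(L^4)$ sets $A$
such that, for every $\ell$,
\begin{equation}\label{goal}
|\{x\in A:|f-\ell|\le\delta\}|^{2b}|A|^{1-2b}\lesssim L^2\nu^{-2b}B'\delta^b.
\end{equation}
Since $\nu^{-2b}\lesssim\tau^{-8}$ and $L^6\lesssim\tau^{-1}$, scaling back then
gives \eqref{keyest}. The coefficients of $f$ and all lengths and dilation
factors below are treated as parameters of semialgebraic families.

\medskip\noindent\textbf{Step 1. Labels.}
Let $Z=\{\zeta_1<\zeta_2<\cdots\}$ be a finite set, to which we always add $0$
and $1$. For $t\in[0,1]$, let $\zeta_i$ be the first point of $Z$ nearest to
$t$. If $|t-\zeta_i|<\delta$, call $t$ \emph{exceptional} and label it by $i$.
Otherwise there are unique $r\in2^{\mathbb Z}$ and $j\in\{2,3\}$, and a sign,
such that $t\in\zeta_i\pm[jr,(j+1)r)$. We then label $t$ by $(i,\pm,j,r)$. This
interval has length $r$, avoids $Z$ and lies in $[0,1]$. There are $O(L\,\#Z)$
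labels.

\medskip\noindent\textbf{Step 2. The partition.}
We label $x_3$, $x_2$ and $x_1$, in this order. The sets $Z$ come from Lemma
\ref{remez}, applied to seminorms of the coefficient vector of
$g=g_0+g_1x_1+g_2x_2+g_3x_3+g_4f$.

For fixed $(x_1,x_2)$, the function $g$ is a combination of $1,x_3,f$. Apply
the lemma to $|g(x)|$ in the variable $x_3$, with exponent $2$, and label
$x_3$.

Fix a non-exceptional label of $x_3$. It defines intervals $I_3(x_1,x_2)$ of a
fixed length $r_3$, for those $(x_1,x_2)$ where the label occurs. We regard
them as segments in $\R^3$. For fixed $x_1$, the seminorms
$[g]_{k,I_3(x_1,x_2)}$, $k=0,1,2$, depend only on the coefficients of
\[
(1,x_2,x_3,f),\qquad(x_3,f),\qquad(f),
\]
respectively. Extend them by zero and apply the lemma in $x_2$, with exponents
$3,1,0$. Label $x_2$ by means of the union of the three resulting sets and the
boundary of the set of $x_2$ for which $I_3(x_1,x_2)$ is defined.

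Fix also a non-exceptional label of $x_2$. For those $x_1$ where this pair of
labels occurs, we get an interval $I_2(x_1)$ of length $r_2$, on all of which
$I_3$ is defined. For dyadic $1\le\Lambda\le1/r_3$ consider the strips
\[
\Sigma_\Lambda(x_1):=\bigcup_{x_2\in I_2(x_1)}\Lambda I_3(x_1,x_2).
\]
The seminorms $[g]_{k,\Sigma_\Lambda(x_1)}$, $k=0,1,2$, depend only on the
coefficients of
\[
(1,x_1,x_2,x_3,f),\qquad(x_2,x_3,f),\qquad(f).
\]
Extend them by zero and apply the lemma in $x_1$, with exponents $4,2,0$. Take
the union of the resulting sets over $k$ and $\Lambda$, and add the boundary of
the domain of $I_2$. This gives $O(L)$ points, with which we label $x_1$.

Partition $[0,1]^3$ according to the labels, stopping at the first exceptional
coordinate. There are $O(L^4)$ classes $A$. They belong to one semialgebraic
family, because the last label merely restricts $x_1$ to an interval. A class
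with an exceptional coordinate has measure $O(\delta)$ and so satisfies
\eqref{goal}. Any other class lies in the box defined by $I_1,I_2,I_3$, where
$I_1$ is the interval of the last label, of length $r_1$.

\medskip\noindent\textbf{Step 3. The estimate.}
Fix such a class $A$, and let $g=f-\ell$ and $X=\{x\in A:|g|\le\delta\}$. We
may assume $|X|\ge\delta$. By Lemma \ref{box}, $X$ contains a box given by
intervals $J_j\subset I_j$ of lengths $\alpha_jr_j$, with
$|X|\lesssim L^2\prod_j\alpha_jr_j$. As $|A|\le r_1r_2r_3$, it suffices to show
that
\begin{equation}\label{goal2}
(\alpha_1\alpha_2\alpha_3)^{2b}r_1r_2r_3\lesssim\nu^{-2b}B'\delta^b .
\end{equation}
Define three levels
\[
\eta_1=\alpha_3^{-2}\delta,\qquad
\eta_2=\nu^{-1}\alpha_2^{-3}\eta_1,\qquad
\eta_3=\nu^{-1}\alpha_1^{-4}\eta_2.
\]

Let $x_1\in J_1$. The inequality in $x_3$ gives $[g]_{0,I_3}\lesssim\eta_1$ for
$x_2\in J_2(x_1)$. Since $[g]_2\le[g]_1\le[g]_0$, the inequalities in $x_2$
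give, for all $x_2\in I_2(x_1)$,
\[
[g]_{0,I_3}\lesssim\alpha_2^{-3}\eta_1,\qquad
[g]_{1,I_3}\lesssim\alpha_2^{-1}\eta_1,\qquad
[g]_{2,I_3}\lesssim\eta_1.
\]
Choose a dyadic $\Lambda\ge1$ with $\Lambda\sim\alpha_2^{-b}$. If
$\Lambda>1/r_3$, then Lemma \ref{segment} yields
$\alpha_2^{2b}r_3\lesssim r_3^3\lesssim(\eta_1/\nu)^b$, which implies
\eqref{goal2}. Otherwise the same lemma shows that $|g|\lesssim\eta_2$ on
$\Sigma=\Sigma_\Lambda(x_1)$ for $x_1\in J_1$. The inequalities in $x_1$ now
give, for all $x_1\in I_1$,
\[
[g]_{0,\Sigma}\lesssim\alpha_1^{-4}\eta_2,\qquad
[g]_{1,\Sigma}\lesssim\alpha_1^{-2}\eta_2,\qquad
[g]_{2,\Sigma}\lesssim\eta_2.
\]
These strips have area $\sim\alpha_2^{-b}r_2r_3$. Apply Lemma \ref{strip} to
them with the factor $\alpha_1^{-2b}$.

If the first alternative holds for some $x_1$, then
$\alpha_2^{-b}r_2r_3\lesssim\alpha_1^{-2b}(\eta_2/\nu)^b$, and \eqref{goal2}
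follows. If not, every slice with $x_1\in I_1$ contains a set of area
$\gtrsim\alpha_1^{-2b}\alpha_2^{-b}r_2r_3$ on which $|g|\lesssim\eta_3$. By
Fubini's theorem and \eqref{hyp},
\[
\alpha_1^{-2b}\alpha_2^{-b}r_1r_2r_3\lesssim B'\eta_3^b
=\nu^{-2b}B'\delta^b\alpha_1^{-4b}\alpha_2^{-3b}\alpha_3^{-2b}.
\]
This is \eqref{goal2}.
\end{proof}

\section{Uniform estimates for sublevel sets}\label{sec:unif}

Put $\gamma=1/h_0\le1/2$. By Chebyshev's inequality, for every $\beta<\gamma$
there is some $\Omega$ with
\begin{equation}\label{point}
|\{x\in\Omega:|\phi|\le\eta\}|\lesssim\eta^\beta .
\end{equation}

\begin{prop}\label{unif}
For every $\beta<\gamma$ there is some $\Omega$ such that
$W_\delta(\Omega)\lesssim\delta^\beta$ for all $\delta>0$. Moreover,
$h(x,S)\le h_0$ for all $x\in S$ near $x^0$.
\end{prop}

\subsection{The region close to the origin}

\begin{lemma}\label{near}
Let $0<\beta<\gamma$ and $M\in\mathbb N$, and let $Q_\delta$ be the cube of
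side $\delta^{1/M}$ centered at $0$. Then
$W_\delta(Q_\delta)\lesssim\delta^\beta$ for small $\delta$.
\end{lemma}

\begin{proof}
The cubes grow with $M$, so we may take $M$ large and use the coordinates of
Lemma \ref{coord}. Fix $\beta'\in(\beta,\gamma)$. Let $P$ be the Taylor
polynomial of $\phi$ of degree $M$ at $0$, so that $|\phi-P|\le\delta$ on
$Q_\delta$. The function
\[
V(\delta):=\sup_\ell v(\{x\in Q_\delta:|P-\ell|\le\delta\})
\]
is positive and semialgebraic, and it tends to zero with $\delta$. Hence
$V(\delta)\sim\delta^b$ for some $b>0$. It suffices to prove $b\ge\beta$; the
logarithm from Lemma \ref{box} is harmless because $\beta<\gamma$ is arbitrary.

Suppose that $b<\beta$. Choose $\ell_s$ semialgebraically in $s$ so that
$E_s=\{x\in Q_s:|P-\ell_s|\le s\}$ has measure $\gtrsim s^b$. Then
$\nabla\ell_s\to0$ as $s\to0$, for otherwise $|E_s|=O(s)$ along a sequence.
Since $E_s\ne\emptyset$, also $\ell_s(0)\to0$.

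The span of the four coefficients of $\ell_s$, as functions of $s$, therefore
has a basis $s^{a_j}(1+o(1))$ with distinct $a_j>0$. The functions $1,s^{a_j}$
are linearly independent on $[1/2,1]$. After rescaling $s$, we can thus bound
the coefficient of $1$ in the function $s\mapsto P(x)-\ell_s(x)$:
\[
|P(x)|\lesssim\sup_{\delta/2\le s\le\delta}|P(x)-\ell_s(x)|,
\]
uniformly in $x$ and in small $\delta$. Also, $[\delta/2,\delta]$ avoids any
fixed finite set when $\delta$ is small. Lemma \ref{remez} with $r=4$ now shows
that
\[
|\{s\in[\delta/2,\delta]:x\in E_s\}|\lesssim K^{-1/4}\delta
\quad\text{if }|P(x)|\ge K\delta,
\]
because the set on the left has boundedly many components.

For $\eta\ge\delta$ we have $Q_\delta^*\subset Q_{C\eta}$. So Proposition
\ref{key} applies to $Q_\delta$ with $D=M$ and $B\sim\log^2(1/\delta)$. Average
$|E_s|$ over $s\in[\delta/2,\delta]$, and use \eqref{point} for the part where
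$|P|<K\delta$. For $K\ge1$ this gives
\[
\delta^b\lesssim(K\delta)^{\beta'}+\sum_A\min\{W_\delta(A),K^{-1/4}|A|\}
\lesssim(K\delta)^{\beta'}+K^{-(1-2b)/4}\delta^{b-10/M}.
\]
Take $K=\delta^{\beta/\beta'-1}$. If $10/M<(1-\beta/\beta')(1-2\beta)/4$, both
terms are $o(\delta^b)$, which is a contradiction.
\end{proof}

\subsection{Heights of plane sections}

It remains to consider points $x$ and levels $\delta$ smaller than every power
of $|x|$. There the flat part of $\phi$ matters, and we use the stability of
functions of two variables.

For a smooth germ $f$ on $\R^2$ with $f(0)=0$ and $\nabla f(0)=0$, let
$\iota(f)\in[0,1]$ be the reciprocal of Varchenko's height \cite{V}, which is
the supremum of the Newton distances of $f$ over all smooth local coordinate
systems. Equivalently, $\iota(f)$ is the infimum of $\kappa_1+\kappa_2$ over
the weights $\kappa_1,\kappa_2\ge0$ such that, in some coordinate system, every
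Taylor monomial $y_1^iy_2^j$ of $f$ satisfies $\kappa_1i+\kappa_2j\ge1$.

\begin{lemma}\label{height}
The following hold.
\begin{enumerate}
\item[(a)] If $D^2f(0)\ne0$, then $\iota(f)\ge1/2$. Adding $O(|y|^N)$ to $f$
changes $\iota(f)$ by at most $2/N$.
\item[(b)] If $c>\iota(f)+2/N$, then
$v(\{|y|\le\eta^{1/N}:|f|\le\eta\})\ge\eta^c$ for small $\eta$.
\item[(c)] There is some $b<\gamma$ such that $\iota$ takes no value in
$(b,\gamma)$.
\item[(d)] Let $f$ be a polynomial of degree at most $N$, and let
$0<c<\iota(f)$. There are a neighborhood $V$ of $0$ and a constant $C$ such
that $|\{y\in V:|\tilde f|\le\eta\}|\le C\eta^c$ for all $\eta>0$ and all
polynomials $\tilde f$ of degree at most $N$ sufficiently close to $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim in (a) is immediate. For the second, replace $\kappa_j$ by
$\kappa_j+1/N$. In the corresponding coordinates, $|f|\le\eta$ on a rectangle
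with sides $\sim\eta^{\kappa_j+1/N}$, and Lemma \ref{box} gives (b).

For (c), it suffices to exclude a strictly decreasing sequence of Newton
distances. A non-integer distance $d$ is determined by an edge with lattice
endpoints $(i,j)$ and $(i',j')$, where $i<d<j$ and $j'<d<i'$. Along a
subsequence, $i$ and $j'$ would be constant, and $j$ and $i'$ non-decreasing.
But then $d$ is non-decreasing.

Part (d) follows from Karpushkin's theorem \cite{K}; see also \cite{PSS}. That
theorem bounds $\int e^{i\lambda\tilde f}a\,dy$ by
$C|\lambda|^{-\iota(f)}\log|\lambda|$ for $|\lambda|\ge2$, if $a$ is smooth and
supported near $0$, uniformly over small analytic perturbations $\tilde f$ of
$f$. Take $a\ge0$ and apply Fourier inversion to a bump function of
$\tilde f/\eta$.
\end{proof}

For a germ in three variables, let $\iota$ be the maximum of $\iota$ over its
restrictions to the three coordinate planes. Parts (a) and (c) remain true, and
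so does (d), by Fubini's theorem. Put
\[
\phi^x(y):=\phi(x+y)-\phi(x)-\nabla\phi(x)\cdot y.
\]
Let $P_x$ be the Taylor polynomial of $\phi^x$ of degree $N$ at $0$. It lies in
the space $\mathcal P$ of polynomials of degree at most $N$ without affine
part, on which we fix a Euclidean norm.

\begin{lemma}\label{flat}
Let $b+4/N<\gamma$. There is a constant $C$ such that $|P_x-P|\ge|x|^C$ for all
small $x\ne0$ and all $P\in\mathcal P$ with $\iota(P)\le b$.
\end{lemma}

\begin{proof}
Only $P$ in the closed unit ball about $P_0$ need be considered. Choose
rationals $c_1,c_2$ with $b+2/N<c_1$ and $c_1+2/N<c_2<\gamma$. For $j=1,2$, let
$\omega_j(P)$ be the supremum of those $\omega\in[0,1]$ for which
\[
v(\{y\in\Pi:|y|\le\eta^{1/N},\ |P(y)|\le\eta\})\ge\eta^{c_j}
\]
for all $0<\eta<\omega$ and all three coordinate planes $\Pi$. These functions
are semialgebraic. Let $Y_0$ be the closure of $\{\omega_1>0\}$. By Lemma
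\ref{height}(b), this compact set contains every $P$ with $\iota(P)\le b$. By
(d), $\iota\le c_1$ on $Y_0$. Hence, by (a) and (b), the elements of $Y_0$ have
no quadratic terms and satisfy $\omega_2>0$.

Call a compact semialgebraic set $Y\subset Y_0$ \emph{approached} if there are
$0\ne x_k\to0$ with $\dist(P_{x_k},Y)\le|x_k|^k$. If the lemma fails, $Y_0$ is
approached. Choose an approached set $Y$ of least dimension, with its sequence
$x_k$.

The function $\omega_2$ is continuous on $Y\setminus Y'$ for some closed
semialgebraic $Y'\subset Y$ of lower dimension. By \L ojasiewicz's inequality
it is bounded below there by a multiple of a power of $\dist(\cdot,Y')$, which
we read as $1$ if $Y'$ is empty. Since $Y'$ is not approached,
$\dist(P_x,Y')$ is at least a fixed power of $|x|$ for small $x$. Thus there is
a constant $C_1$ such that, for large $k$, the points of $Y$ nearest to
$P_{x_k}$ satisfy $\omega_2\ge|x_k|^{C_1}$. We take $C_1$ to be an integer.

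Fix an integer $M>C_1$. Define $\tilde P_x$ like $P_x$, but with $\phi$
replaced by its Taylor polynomial of degree $N+M$ at $0$. Then
$\tilde P_x-P_x=O(|x|^{M+1})$. The set of $x\ne0$ for which some $P\in Y$
satisfies
\[
|\tilde P_x-P|\le|x|^M,\qquad\omega_2(P)\ge|x|^{C_1}
\]
is semialgebraic and contains $x_k$ for large $k$. It therefore contains an arc
$x(s)$ tending to $0$. We parametrize it so that one coordinate equals $\pm s$,
$|x(s)|\sim s$ and $|x'(s)|\lesssim1$. Since $P$ has no quadratic terms,
$D^2\phi(x(s))=O(s^M)$. By integration, $\nabla\phi$ and $\phi$ are also
$O(s^M)$ along the arc.

Let $s_0$ be small and $\eta=s_0^M$. For $s_0/2\le s\le s_0$, the corresponding
$P$ has $\omega_2(P)>\eta$, and $\phi(x(s)+y)=P(y)+O(\eta)$ for
$|y|\le\eta^{1/N}$. So the plane on which the chosen coordinate is $\pm s$
contains a set of area at least $\eta^{c_2}$ on which $|\phi|\lesssim\eta$.
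Integrating in $s$ and using \eqref{point}, we get
$s_0^{1+Mc_2}\lesssim s_0^{M\beta}$ for any fixed $\beta\in(c_2,\gamma)$. This
is false if $M$ is large.
\end{proof}

\subsection{Proof of Proposition \ref{unif}}

Choose $N$ and a rational $b$ with $\beta+3/N<b<\gamma-4/N$. Let $\mathcal B$
be the semialgebraic set of $(P,\delta)\in\mathcal P\times(0,1]$ such that
$|P-P_0|\le1$ and, for some $\ell$,
\[
v(\{|y|\le\delta^{1/N}:|P-\ell|\le\delta\})\ge\delta^b .
\]
We claim that $(P_x,\delta)\notin\mathcal B$ when $x$ and $\delta$ are small.
Granting this, cover $\Omega$ by $O(\delta^{-3/N})$ balls of radius
$\delta^{1/N}$. Taylor's formula and Lemma \ref{box} then give
$W_\delta(\Omega)\lesssim\delta^{b-3/N}\log^2(1/\delta)\lesssim\delta^\beta$
for small $\delta$, which suffices.

Suppose that $(P_{x_k},\delta_k)\in\mathcal B$ with $x_k\to0$ and
$\delta_k\to0$. Lemma \ref{near}, with an exponent in $(b,\gamma)$, shows that
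for every $M$ we have $\delta_k\le|x_k|^M$ when $k$ is large. Let
$Y=\{P:(P,0)\in\overline{\mathcal B}\}$. \L ojasiewicz's inequality on
$\overline{\mathcal B}$ bounds $\dist(P_{x_k},Y)$ by a multiple of a positive
power of $\delta_k$. This distance is therefore $O(|x_k|^M)$ for every $M$.

On the other hand, let $P\in Y$ be the limit of $P^{(j)}$, where
$(P^{(j)},\delta^{(j)})\in\mathcal B$ and $\delta^{(j)}\to0$. The associated
$\ell^{(j)}$ tend to zero, as in Lemma \ref{near}. Thus
$P^{(j)}-\ell^{(j)}\to P$, and Lemma \ref{height}(d) forces $\iota(P)\le b$.
This contradicts Lemma \ref{flat} and proves the claim.

For the second assertion, take $b$ from Lemma \ref{height}(c), and $N$ with
$b+6/N<\gamma$. For small $x\ne0$, Lemma \ref{flat} gives $\iota(P_x)>b+2/N$.
Hence $\iota(\phi^x)>b$, and so $\iota(\phi^x)\ge\gamma$.

Fix such an $x$ and a large integer $N'$. The Taylor polynomial of $\phi^x$ of
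degree $N'$ at $0$ has $\iota\ge\gamma-2/N'$, and the Taylor polynomials of
$\phi^x$ at nearby points are small perturbations of it. Lemma \ref{height}(d)
and a covering by balls of radius $\eta^{1/N'}$ give
$|\{|\phi^x|\le\eta\}|\lesssim\eta^{\gamma-6/N'}$ in some neighborhood of $0$.
As $N'$ is arbitrary, $h\le1/\gamma$ at the point of $S$ above $x$. \qed

\section{Estimation of the maximal operator $\M$}\label{sec:max}

Part (b) of Theorem \ref{main} is contained in Proposition \ref{unif}; fix $U$
accordingly. By a partition of unity, it suffices to prove the following for
each $0<\beta<\gamma$: if $\rho$ is supported close enough to $x^0$, depending
on $\beta$, then $\M$ is bounded for $p>1/\beta$, and $\widehat{\rho d\sigma}$
decays to every order less than $\beta$. Indeed, by (b) this statement then
applies at every point of $U$. So we may assume that
$W_\delta(\Omega)\lesssim\delta^\beta$, that on $\Omega$ the function $\phi$ is
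$(\beta,c)$-nondegenerate with $|\partial_3^m\phi|\gtrsim1$ and
$|\nabla\phi|\le1/2$, and that $\rho$ is supported above a compact subset of
$\Omega$.

Write $\xi=(\xi',\xi_4)$. For $|\xi'|\ge|\xi_4|$, the function
$\widehat{\rho d\sigma}$ and its derivatives decrease rapidly. This region and
the low frequencies are controlled by the Hardy--Littlewood maximal operator.
Decompose the remaining frequencies by operators $\Delta_\lambda$ with
multipliers $\chi(\xi/\lambda)$, where $\lambda$ is large and dyadic, and where
$\chi\in C_0^\infty$ is supported in $\{|\xi|\sim|\xi_4|\sim1\}$. Put
\[
\M_\lambda f:=\sup_{1\le t\le2}|A_t\Delta_\lambda f|.
\]
By scaling, and since
$\sum_{k\in\mathbb Z}\|\Delta_{2^k}f\|_p^p\lesssim\|f\|_p^p$ for $p\ge2$ and
any such $\chi$,
\begin{equation}\label{LP}
\|\M\|_{p\to p}\lesssim1+\sum_\lambda\|\M_\lambda\|_{p\to p},
\qquad2\le p<\infty.
\end{equation}
We also use the standard inequality
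\begin{equation}\label{sob}
\Big\|\sup_{1\le t\le2}|F|\Big\|_q\lesssim\lambda^{1/q}
\big(\|F\|_{L^q(dx\,dt)}+\lambda^{-1}\|\partial_tF\|_{L^q(dx\,dt)}\big).
\end{equation}
For $F=A_t\Delta_\lambda f$, the function $\lambda^{-1}\partial_tF$ is a sum of
terms of the same form as $F$, with $\rho$ and $\chi$ multiplied by
coordinates. It obeys the same estimates as $F$ below.

\subsection{The estimate at $p=1/\beta$}

\begin{lemma}\label{crit}
For $p=1/\beta$ and every $\ve>0$,
$\|\M_\lambda\|_{p\to p}\lesssim\lambda^\ve$.
\end{lemma}

\begin{proof}
Let $D$ be large, $\delta=1/\lambda$ and $\tau=\delta^{1/D}$. Write
$\rho\,d\sigma=a(x)\,dx$, cover the support of $a$ by $O(\tau^{-3})$ grid cubes
$Q$ of side $\tau$, and partition each of them by Proposition \ref{key}, with
$b=\beta$. If $A$ is one of the pieces, or $Q$ itself, then
\begin{equation}\label{FT}
\Big|\int_Ae^{-i(\xi'\cdot x+\xi_4\phi(x))}a(x)\,dx\Big|\lesssim W_\delta(A),
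\qquad|\xi|\sim|\xi_4|\sim\lambda.
\end{equation}
To see this, let $P$ be the Taylor polynomial of $\phi$ of degree $D$ at $x_Q$.
After $Q$ is rescaled to the unit cube, $ae^{-i\xi_4(\phi-P)}$ has uniformly
bounded derivatives near that cube. It therefore agrees on the cube with a
Fourier integral whose density has bounded $L^1$-norm. Absorb the exponentials
into the linear part of the phase, and apply Lemma \ref{stat}.

By \eqref{sob}, \eqref{FT} and Plancherel's theorem, the part of $\M_\lambda$
coming from $A$ has norm $O(\lambda^{1/2}W_\delta(A))$ on $L^2$. Its norm on
$L^\infty$ is $O(|A|)$. Interpolation and \eqref{keyest} give
\[
\|\M_\lambda\|_{p\to p}\lesssim
\lambda^\beta\sum_Q\sum_{A\subset Q}W_\delta(A)^{2\beta}|A|^{1-2\beta}
\lesssim\tau^{-12}=\lambda^{12/D}.\qedhere
\]
\end{proof}

Summing \eqref{FT} over the cubes gives
$\widehat{\rho d\sigma}(\xi)=O(|\xi|^{3/D-\beta})$. This proves Theorem
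\ref{main}(c).

\subsection{A gain for large exponents}

The following is a weak form of the smoothing estimates of Oh \cite{O}. We
include the short proof of this form.

\begin{lemma}\label{gain}
For all sufficiently large $q<\infty$ there is some $c>0$ with
$\|\M_\lambda\|_{q\to q}\lesssim\lambda^{-c}$.
\end{lemma}

\begin{proof}
We use the local smoothing theorem of Mockenhaupt, Seeger and Sogge \cite{MSS}
in the following form (compare \cite{I} and \cite[Section 3.1]{IKM}). There is
some $c_0>0$ such that the averages over the $t$-dilates of a plane arc map
functions in $L^4(\R^2)$ with frequencies $|\xi|\ge R\ge1$ into
$L^4(\R^2\times[1,2])$ with norm $O(R^{-1/4-c_0})$. This is uniform over small
smooth perturbations of a fixed arc of a parabola, and over bounded sets of
smooth cut-offs.

By \eqref{sob}, we need the bound $\lambda^{-1/q-c}$ for $A_t\Delta_\lambda$
from $L^q$ to $L^q(dx\,dt)$. This norm does not change if the surface is
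translated. By Minkowski's inequality, it therefore suffices to treat,
uniformly in $(x_1,x_2)$, the plane curves $s\mapsto(s,\phi(x_1,x_2,s))$,
acting on functions with frequencies $|\xi_4|\sim\lambda$.

Take a smooth partition of unity in $s$ at the scale $r=\lambda^{-2\ve}$. Since
$|\partial_3^m\phi|\gtrsim1$, the intervals containing a point where
$|\partial_3^2\phi|\le\lambda^{-\ve}$ have total length $O(\lambda^{-\ve/m})$.
This also bounds their contribution on every $L^q$.

On any other interval, an affine map with horizontal scale $r$ and vertical
scale $r^2|\partial_3^2\phi|\ge\lambda^{-5\ve}$ turns the arc into an
$O(\lambda^{-\ve})$-perturbation of a parabola. The frequencies become
$\gtrsim\lambda^{1-5\ve}$. For a small fixed $\ve$, these intervals thus
contribute in total $O(\lambda^{-1/4-c_0/2})$ on $L^4$, and $O(1)$ on
$L^\infty$. Altogether we obtain $\lambda^{-\ve/m}+\lambda^{-(1+2c_0)/q}$ on
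$L^q$, which suffices for $q>\max\{4,m/\ve\}$.
\end{proof}

Given $1/\beta<p<\infty$, choose $q>p$ in Lemma \ref{gain} and interpolate with
Lemma \ref{crit}. If $\ve$ is small enough, $\|\M_\lambda\|_{p\to p}$ decays
like a power of $\lambda$, and \eqref{LP} completes the proof of Theorem
\ref{main}. \qed

\section{Proofs of Corollary \ref{cor} and Theorem \ref{counter}}
\label{sec:rest}

\subsection{Proof of Corollary \ref{cor}}

In (a), \cite[Theorem 1.11]{IKM} states that the decay hypothesis makes
$d_H^{-1/p}\rho$ integrable for every hyperplane $H$ and every $p>1/\beta$.
Thus $h(x,S)\le1/\beta$ everywhere, and we apply Theorem \ref{main} with a
partition of unity.

In (b) and (c), necessity is the theorem of \cite{IS1}. Conversely, \eqref{IS}
gives $h(x,S)\le p$ at every transversal point. In (c) the inequality is strict
by the assumption on $p$. In (b) it is strict because, by resolution of
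singularities, the set of $c>0$ for which $|\phi|^{-c}$ is integrable near a
given point is open when $\phi$ is analytic. So Theorem \ref{main} applies near
every transversal point. The non-transversal points in (b) are covered by
\cite[Theorem 1.3]{LLOO}, quoted in the Introduction. \qed

\subsection{Proof of Theorem \ref{counter}}

Each example is the graph of $1+\phi$ over a small neighborhood of $0$, with
$\phi(0)=0$, $\nabla\phi(0)=0$ and $x^0=(0,1)$. All points are then
transversal. We shall have $D^2\phi\ne0$ away from $0$. Near such points,
$d_H^{-1/p}$ is integrable for every $H$ and every $p>2$. Hence \eqref{IS}
reduces to the integrability of $|\phi|^{-1/p}$ near $0$.

Boundedness of $\M$ requires more, namely uniformity in the hyperplane
(cf.\ \cite{IS1,LLOO}). If $\M$ is bounded on $L^p$ and $\rho(x^0)>0$, then for
some $\Omega$
\begin{equation}\label{nec}
\int_\Omega F(\phi-\ell)\,dx\lesssim\|F\|_{L^p(\R)}
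\end{equation}
for all $\ell$ with small coefficients and all even $F\ge0$ which are
non-increasing on $[0,\infty)$. Indeed, let $\pi(z)=z_n-\nabla\ell\cdot z'$,
and test $\M$ on $f(z)=F(\pi(z)/2)\mathbf 1_{|z|\le C}$, with $C$ large. If
$|z'|\le1$ and $t=\pi(z)/(1+\ell(0))$ lies in $[1,2]$, then
\[
\pi\big(z-t(x,1+\phi(x))\big)=-t(\phi-\ell)(x),
\]
so $A_tf(z)$ dominates the left-hand side of \eqref{nec}.

\medskip\noindent\textbf{Parts (a) and (b).}
Let $I_j$, $j\ge1$, be the interval with center $2^{-j}$ and length
$2^{-j}/10$; the intervals $3I_j$ are disjoint. Take rescaled bump functions
$0\le\chi_j,\tilde\chi_j\le1$ which are equal to $1$ on $I_j$ and $2I_j$, and
supported in $2I_j$ and $3I_j$, respectively. Let $w(z)=\exp(-|z|^{-1/2})$. For
numbers $0<a_j,\ve_j\le\exp(-2^j)$, define smooth flat functions $a,b$ by
\[
a=\sum_ja_j\tilde\chi_j,\qquad
b''=\Big(1-\sum_j\chi_j\Big)w+\sum_j\ve_j\chi_j,\qquad b(0)=b'(0)=0.
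\]
Then $b''>0$ away from $0$, and $b(z)\gtrsim z^2w(z/4)$ independently of the
$\ve_j$. The two examples are
\begin{align*}
\phi_1(y,z)&=(|y|^2-a(z))^3+b(z),&&(y,z)\in\R^3\times\R,\\
\phi_2(y,z)&=y^3+b(z),&&(y,z)\in\R\times\R.
\end{align*}
The opening of a point into a sphere in $\phi_1$ is the kind of instability in
three variables discovered by Varchenko \cite{V}.

We first choose the $a_j$ so small that $b\ge2a^3$, and that
$\partial_z^2\phi_1>0$ for $|y|\le1$ and $z\ne0$. The latter is possible,
independently of the $\ve_j$, because $b''=w$ wherever $a$ is not locally
constant. Since $\phi_1(y,0)=|y|^6$ and $\phi_2(y,0)=y^3$, both Hessians vanish
only at $0$. Distinguishing $|y|^2\ge2a$ from $|y|^2<2a$, we find
$\phi_1\ge|y|^6/8$. So $|\phi_1|^{-1/p}$ is integrable for all $p>2$. For
$\phi_2$ we have
\[
\iint|\phi_2|^{-1/3}\,dy\,dz\lesssim\int\log(1/b(z))\,dz<\infty,
\]
and $h(x^0,S)=3$ because $b$ is flat.

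Now let $\ell_j(z)$ be the tangent to $b$ at $2^{-j}$. Then $\ell_j\to0$, and
$|b-\ell_j|\le\ve_j$ on $I_j$. Take
$F_j(s)=(|s|+\ve_j)^{-1/3}\mathbf 1_{|s|\le1}$, so that
$\|F_j\|_3\sim\log^{1/3}(1/\ve_j)$. For $z\in I_j$, the function $\phi_i-b$
vanishes to third order on $|y|^2=a_j$, respectively on $y=0$. Hence, for
$i=1,2$ and small $\ve_j$,
\[
\int_{I_j}\int_{|y|^2\le2a_j}F_j(\phi_i-\ell_j)\,dy\,dz\ge c_j\log(1/\ve_j),
\]
with $c_j>0$ independent of all the $\ve_k$. Choose $\ve_j$ so small that
$c_j\log^{2/3}(1/\ve_j)\ge j$. Then \eqref{nec} fails for $p=3$. Thus $\M$ is
unbounded on $L^3$, and, by interpolation with $L^\infty$, on every $L^p$ with
$p\le3$.

\medskip\noindent\textbf{Part (c).}
For $(y,z)\in\R^{20}\times\R^2$ put
\[
\phi=|y|^{58}+w_1^{14}+w_2^{14},\qquad w_1=z_1-|y|^2,\quad w_2=z_2-|y|^4.
\]
The Hessian vanishes only at $0$. In the coordinates $(y,w)$ we read off
\[
\gamma:=1/h(x^0,S)=\tfrac{10}{29}+\tfrac17<\tfrac12.
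\]
For small $s>0$, let $c_0+c_1r+c_2r^2$ be the second order Taylor polynomial of
$r^{29}$ at $r=s^2$. Its coefficients are $O(s^{54})$. With
$\ell=c_0+c_1z_1+c_2z_2$ and $r=|y|^2$,
\[
\phi-\ell=(r^{29}-c_0-c_1r-c_2r^2)+\sum_{i=1}^2(w_i^{14}-c_iw_i).
\]
Let $\ve=s^{58+2/13}$, so that $s^{54}\ve^{1/14}=\ve$. Then
$|\phi-\ell|\le C\ve$ on the set where $|r/s^2-1|\le s^{2/39}$ and
$|w_1|,|w_2|\le\ve^{1/14}$. The measure of this set is comparable to
\[
s^{20+2/39}\ve^{1/7}=\ve^\gamma s^{2/39-20/377}.
\]
Since $2/39<20/377$, this equals $\ve^{\gamma'}$ for some $\gamma'<\gamma$.
Taking $F=\mathbf 1_{[-C\ve,C\ve]}$, we see that \eqref{nec} fails for
$1/\gamma<p<1/\gamma'$, although \eqref{IS} holds for these $p$. \qed

\end{document}
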